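\documentclass{article}

\usepackage{amsmath, amssymb, amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\numberwithin{equation}{section}

\title{Blow up for co-rotational wave maps with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Finite time blow up is proven for co-rotational wave maps from $\R^{2+1}$ to the round sphere with data of large amplitude. Let $(\varphi_0,\varphi_1)$ be any nonzero pair in the energy space which has compact support, or has one vanishing component. Then the solution of $-u_{tt}+u_{rr}+r^{-1}u_r=r^{-2}\sin u\cos u$ with data $A(\varphi_0,\varphi_1)$ blows up for every large $A$. This is the large data conjecture of Bizo\'n, Chmaj, and Tabor, with size measured by the amplitude. It is deduced from an a priori bound: a solution of energy $\En$ which vanishes at $r=0$ and exists for $|t-t_0|<r_0$ satisfies $|u(t_0,r_0)|\leq C\log^2(2+\En)$. Nothing is assumed about the degree of the map or its distance to a harmonic map.
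\end{abstract}

\section{Introduction}

A co-rotational wave map (see \cite{SS}) from $\R^{2+1}$ into the round sphere is described by its colatitude $u(t,r)$, which solves
\begin{equation}\label{wm}
-u_{tt}+u_{rr}+\frac1r u_r=\frac{f(u)}{r^2},\qquad f(u)=\sin u\cos u.
\end{equation}
The purpose of this paper is to show that large solutions of this equation become singular in finite time.

The energy
\begin{equation}
\En(u)=\frac12\int_0^\infty\left[u_t^2+u_r^2+\frac{\sin^2u}{r^2}\right]r\,dr
\end{equation}
is conserved and does not change under scaling. Struwe \cite{St} proved that a singularity can form only through the concentration of a harmonic map at the origin. Solutions which behave in this way were constructed by Krieger, Schlag, and T\u ataru \cite{KST} and by Rapha\"el and Rodnianski \cite{RR}, and in higher equivariance classes by Rodnianski and Sterbenz \cite{RS}. C\^arstea \cite{Ca} carried the construction of \cite{KST} over to surfaces of revolution. Many further regimes are now known, see \cite{GK,Ro,JLR,Je} and, for $2$-equivariant maps with several bubbles, \cite{JK,KP}. In all of these works the solution is a small perturbation of a concentrating profile that is prepared in advance. For arbitrary data there is the soliton resolution theorem of Duyckaerts, Kenig, Martel, and Merle \cite{DKMM} and of Jendrej and Lawrie \cite{JL}. It describes both the global and the singular solutions, but it does not say which of the two cases occurs.

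This question is older than the constructions. Bizo\'n, Chmaj, and Tabor \cite{BCT} solved \eqref{wm} numerically for one-parameter families of data, such as
\begin{equation}\label{bct}
u(0,r)=A\,(r/R)^3e^{-((r-R)/\delta)^4},\qquad u_t(0,r)=0,
\end{equation}
and observed blow up for all $A$ above a critical value (see also \cite{IL}). Their Conjecture 1 is that large data blow up. It is worded in terms of large energy, but energy alone cannot be the condition, since a linear wave of any energy, taken at a late enough time, gives data for a solution that scatters. The conjecture is therefore understood here in the way it was tested: the profile is fixed and the amplitude is large. In this form it is proven in Theorem \ref{thm-large}, which also gives open cones of blow up data in the energy space. To the author's knowledge it was open even for the family \eqref{bct}.

The result is a consequence of Theorem \ref{thm-bound}: if
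\begin{equation}
|u(t_0,r_0)|>C\log^2(2+\En(u))
\end{equation}
at a single point, then there is a singularity at a time $t$ with $|t-t_0|<r_0$. A criterion in terms of the size of $u$ was suggested in \cite{BCT} by analogy with the harmonic map heat flow, for which Chang, Ding, and Ye \cite{CDY} obtained one from the comparison principle. No such principle holds for the time evolution of \eqref{wm}. The substitute used here comes from treating $r$ as the evolution variable.

In section \ref{quiet} the equation is solved towards the axis. The Riemann function of this problem is positive, and together with $|f'|\leq1$ this shows that near the axis a solution is almost static on all scales, for most times. The closest earlier result is the theorem of \cite{DKMM} that solutions without radiation are static. The estimate given here is linear in the energy, which is what makes it useful for large data. The use of the fundamental solution of the radial wave equation for wave maps goes back to Christodoulou and Tahvildar-Zadeh \cite{CT}.

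In section \ref{backlund} the equation is solved away from the axis. The classical B\"acklund transformation of the sine-Gordon equation is adapted to \eqref{wm}. It is no longer compatible, but the defect has a sign, and this yields a maximum principle. Its linearization is the Bogomol'nyi factorization used in \cite{RS,RR}. Section \ref{pair} deduces that two adjacent bubbles of the same sign cannot persist, even when any number of alternating bubbles lie inside them. In section \ref{axis} a compactness argument of the type used in \cite{St} turns this into the bound $|u|\leq3\pi/2$ near the axis, for most times. The proofs of the theorems are completed in section \ref{end}. Appendix \ref{appendix} contains the linear estimates.

The roundness of the target is used in the inequality $|f'|\leq1$ and in Lemma \ref{sign}. Other surfaces of revolution and higher equivariance classes are not treated, and it is not claimed that the power of the logarithm is optimal.

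\section{Setup}\label{setup}

\subsection{The Equation}

Let $\Delta=\partial_r^2+r^{-1}\partial_r$ and $\Box=\Delta-\partial_t^2$, so that \eqref{wm} reads $\Box u=r^{-2}f(u)$. The equation is invariant under translation and reflection of time, under scaling, and under $u\to m\pi\pm u$, $m\in\Z$. A function of finite energy has limits in $\pi\Z$ at $r=0$ and $r=\infty$. Unless the contrary is stated, solutions are normalized by $u(t,0)=0$. The energy space $\Hs$ has the norm
\begin{equation}
\|(u_0,u_1)\|_\Hs^2=\int_0^\infty\left[u_1^2+(\partial_ru_0)^2+r^{-2}u_0^2\right]r\,dr,
\end{equation}
which controls $\sup|u_0|$.

The following facts are standard (see \cite{ST,SS} and \cite[section 2]{JL}). Data of finite energy determine a unique solution on a maximal interval $(T_-,T_+)$. The solution is said to blow up if $T_+<\infty$, and this requires concentration of energy at the origin. If the data extend to smooth odd functions of $r$, then so does the solution on all of $(T_-,T_+)$, and it will be called smooth. On compact subintervals the solution depends continuously on the data with respect to the $\Hs$ distance. It is therefore a uniform limit there of smooth solutions whose energies converge to its own.

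Throughout, $E=2+\En(u)$. Since $\En(u)\geq\int|u_r\sin u|\,dr$,
\begin{equation}\label{trivial}
|u|\leq2E.
\end{equation}
Lebesgue norms are taken with respect to $dt$, $dr$, or $dt\,dr$, without a weight, and $x_\pm=\max(\pm x,0)$.

\subsection{The Harmonic Map}\label{harmonic}

For a time independent solution $U$ on $(0,\infty)$ the quantity
\begin{equation}
c_U=(rU')^2-\sin^2U
\end{equation}
is constant. If $c_U>0$, then $U$ is unbounded near $r=0$. If $c_U=0$, then $U$ is either a constant $m\pi$ or a bubble $m\pi\pm Q_\mu$, where $m\in\Z$, $\mu>0$, and
\begin{equation}
Q(r)=2\arctan r,\qquad Q_\mu(r)=Q(r/\mu),\qquad rQ_\mu'=\sin Q_\mu.
\end{equation}

\subsection{The Theorems}

\begin{thm}\label{thm-bound}
There is an absolute constant $C$ such that every finite energy solution of \eqref{wm} which exists for $|t-t_0|<r_0$ satisfies
\begin{equation}
|u(t_0,r_0)|\leq C\log^2(2+\En(u)).
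\end{equation}
\end{thm}

For instance, data $(u_0,0)$ which violate this bound at $r_0$ have $T_+<r_0$.

Given $\varphi=(\varphi_0,\varphi_1)\in\Hs$, let $v$ be the radial solution of the free wave equation $\Box v=0$ on $\R^{2+1}$ with data $\varphi$. The time at which $v$ reaches the axis is
\begin{equation}
T_*(\varphi)=\sup\{T\geq0:\ v=0\text{ for }0<r<t<T-r\}.
\end{equation}

\begin{thm}\label{thm-large}
Let $\varphi\in\Hs$ be nonzero. For every $T>T_*(\varphi)$ there are $A_0,c>0$ such that all data with
\begin{equation}
\|(u_0,u_1)-A\varphi\|_\Hs\leq cA\quad\text{for some }A\geq A_0
\end{equation}
blow up at a time $T_+\leq T$. If the data are smooth, $u_r(t,0)$ is unbounded as $t\uparrow T_+$. Moreover:
\begin{itemize}
\item[i)] if $\varphi$ has compact support in $[0,\infty)$, then $T_*(\varphi)<\infty$;
\item[ii)] if $\varphi_0=0$ or $\varphi_1=0$, then $T_*(\varphi)=\inf\operatorname{supp}\varphi$, and the blow up time of the data $A\varphi$ converges to this number as $A\to\infty$;
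\item[iii)] in all cases, at least one of $T_*(\varphi_0,\pm\varphi_1)$ is finite, so that for large $A$ the data $A\varphi$ blow up in at least one time direction.
\end{itemize}
\end{thm}

The family \eqref{bct} falls under ii). Both theorems rest on the following estimate.

\begin{thm}\label{thm-axis}
There is an absolute constant $C$ such that, for every finite energy solution of \eqref{wm} on a bounded interval $I$ and every $a>0$,
\begin{equation}
\Big|\Big\{t\in I:\ \sup_{r\leq a}|u(t,r)|>\frac{3\pi}2\Big\}\Big|\leq CE\,a^{1/4}|I|^{3/4}.
\end{equation}
\end{thm}

\begin{cor}\label{degree}
Every finite energy solution with $|u(0,\infty)|\geq2\pi$ blows up in both time directions.
\end{cor}

\section{Quiet Regions}\label{quiet}

Let $\Omega(t_0,a)=[t_0-a,t_0+a]\times(0,a]$. The following notion is scale invariant.

\begin{dfn}
A solution $u$ is $\epsilon$-quiet on $\Omega$ if
\begin{equation}
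r\int_Ju_t(t,r)^2\,dt\leq\epsilon^2
\end{equation}
for every segment $J\times\{r\}\subset\Omega$ with $|J|\leq r$.
\end{dfn}

\begin{pp}\label{p-quiet}
For every $\epsilon>0$ there is a constant $C_\epsilon$ with the following property. If $u$ is a smooth solution on $[-3,3]$ and $0<a\leq1$, then $u$ is $\epsilon$-quiet on $\Omega(t_0,a)$ for all $t_0\in[-1,1]$ outside a set of measure at most $C_\epsilon Ea^{1/4}$.
\end{pp}

\begin{proof}
Let $0\leq\chi(r)\leq1$ be smooth, equal to $1$ for $r\leq1/2$ and to $0$ for $r\geq1$. Let $K$ be the Riemann function \eqref{K}. Lemma \ref{riemann}, applied to $u_t$, gives $u_t=v_0+v_1$ for $|t|\leq2$, $r\leq1/4$, where
\begin{align}
v_0(\cdot,r)&=\int_{1/2}^1\left[\partial_\tau K*(2\chi'u_\rho)+K*(u_t\Delta\chi)\right]\rho\,d\rho,\\
v_1(t,r)&=\int_r^1\int K(t-s;r,\rho)\,\partial_s[f(u(s,\rho))]\,ds\,\chi(\rho)\frac{d\rho}\rho,\label{v1}
\end{align}
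and $*$ is convolution in time. Since $|f|\leq1/2$ and $\partial_\tau K$ has mass at most $2(r\rho)^{-1/2}$, the inner integral in \eqref{v1} is bounded by $(r\rho)^{-1/2}$. Therefore $|rv_1|\leq2$, and the region $\rho>\Lambda r$ contributes at most $2\Lambda^{-1/2}$ to $|rv_1|$.

\textbf{The free part.} Let $r\leq a\leq1/16$ and $1/2\leq\rho\leq1$. The measure $\sqrt r(K+|\partial_\tau K|)$ has mass $O(1)$. Its mass on $|\tau|\leq\rho-2\sqrt a$ is $O(a^{1/8})$, because $K$ is monotone in $|\tau|$ there, the argument $\sigma$ in \eqref{K} is at least $a^{-1/2}/8$, and $\F(\sigma)\lesssim\sigma^{-1/4}$. By Minkowski's inequality the quantity
\begin{equation}
\eta(t_0)=\sup_{r\leq a}\sqrt r\,\|v_0(\cdot,r)\|_{L^2(|t-t_0|\leq a)}
\end{equation}
satisfies
\begin{equation}
\eta(t_0)^2\lesssim\int_{1/2}^1\int_{||s-t_0|-\rho|\leq3\sqrt a}(u_t^2+u_r^2)(s,\rho)\,ds\,d\rho+Ea^{1/4}.
\end{equation}
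Hence $\int_{-1}^1\eta(t_0)^2\,dt_0\lesssim Ea^{1/4}$. For a small $\eta>0$, to be chosen, it follows that $\eta(t_0)\leq\eta$ outside a set of measure $O(\eta^{-2}Ea^{1/4})$. Fix such a $t_0$.

\textbf{The nonlinear part.} For $h\leq a$ let $M(h)=\sup_{\Omega(t_0,h)}|rv_1|\leq2$. Write $M=M(h)$, put $\Lambda=\eta^{-2}$, and take $(t,r)\in\Omega(t_0,h/(2\Lambda))$. The region $\rho>\Lambda r$ contributes at most $2\eta$ to $|rv_1(t,r)|$. The rest of the domain of integration lies in $\Omega(t_0,h)$, where $|f'|\leq1$ gives
\begin{equation}\label{dom}
|\partial_sf(u)|\leq M/\rho+|v_0|.
\end{equation}
By Lemma \ref{riemann} ii) and the Cauchy--Schwarz inequality, the integrals over this part satisfy
\begin{equation}\label{border}
r\iint K|v_0|\,ds\frac{d\rho}\rho\lesssim\eta,\qquad
r\iint K\frac M\rho\,ds\frac{d\rho}\rho\leq Mr\int_r^\infty\log\frac\rho r\,\frac{d\rho}{\rho^2}=M.
\end{equation}
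The last constant is exactly $1$, so any gain will produce decay.

On $B=\{2r\leq\rho\leq3r,\ |s-t|\leq\rho/4\}$ there is a lower bound $K\geq c_0/r$. Split $K$ into $K-c_0r^{-1}1_B$ and $c_0r^{-1}1_B$, and let $c_1=c_0\log(3/2)$. By \eqref{dom} and \eqref{border}, the first kernel contributes at most $M-c_1M/2+C\eta$. For the second the integral in $s$ is a difference of two values of $f$. The corresponding values of $u$ differ by at most $M/2+\eta$, and $|f(x)-f(y)|\leq|\sin(x-y)|$. As $M/2\leq1$, the second kernel contributes at most $c_1(\sin(M/2)+\eta)$. Altogether
\begin{equation}
M(h/(2\Lambda))\leq M(h)-cM(h)^3+C\eta
\end{equation}
with absolute constants $c,C>0$.

Choose $\eta\leq\epsilon/2$ so that $C\eta\leq\frac c2(\epsilon/2)^3$. After a number of iterations depending only on $\epsilon$ it follows that $M(\theta a)\leq\epsilon/2$, with $\theta=\theta(\epsilon)>0$. Then $u=u(t,r)$ is $\epsilon$-quiet on $\Omega(t_0,\theta a)$. This proves the proposition for $a\leq\theta/16$. For larger $a$ it holds trivially if $C_\epsilon$ is large.
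\end{proof}

\section{The B\"acklund System}\label{backlund}

Let $\gamma\in C^2(\R)$. For real $u,z$ put $p=u+z$, $q=u-z$, and define
\begin{gather}
\alpha=z+\frac{\gamma(p)-\gamma(q)}2,\qquad\beta=\frac{\gamma(p)+\gamma(q)}2,\qquad\kappa=\frac{\gamma'(p)+\gamma'(q)}2,\\
S=\frac12\left[\gamma'(p)(\gamma(q)-z)+\gamma'(q)(\gamma(p)+z)\right]-f(u).
\end{gather}
Note that $S$ is even in $z$ and $S(u,0)=\gamma(u)\gamma'(u)-f(u)$. Given a smooth solution $u$ of \eqref{wm}, let $z(t,r)$ be a $C^1$ solution of the ordinary differential equation
\begin{equation}\label{z}
rz_r+\alpha=ru_t,
\end{equation}
and define its defect by
\begin{equation}\label{d}
d=rz_t-ru_r+\beta.
\end{equation}
For $\gamma=\sin$, the equations \eqref{z} and $d=0$ become the B\"acklund transformation of the sine-Gordon equation if the factors $r$ and the first term of $\alpha$ are removed.

\begin{lem}\label{system}
The following identities hold:
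\begin{align}
r(\partial_r-\partial_t)p&=\gamma(q)+\tfrac12(q-p)-d,\label{eq-p}\\
r(\partial_r+\partial_t)q&=\gamma(p)+\tfrac12(p-q)-d,\label{eq-q}\\
r\partial_rd+\kappa d&=S.\label{eq-d}
\end{align}
\end{lem}

\begin{proof}
By \eqref{z} and \eqref{d}, the left sides of \eqref{eq-p} and \eqref{eq-q} are $\beta-d-\alpha$ and $\beta-d+\alpha$. Next let $\iota=(\gamma'(p)-\gamma'(q))/2$. Then $\alpha_u=\beta_z=\iota$, $\alpha_z=1+\kappa$, and $\beta_u=\kappa$. Differentiating \eqref{z} in $t$ gives $rz_{rt}=ru_{tt}-\iota u_t-(1+\kappa)z_t$. Therefore
\begin{equation}
rd_r=-r^2\Box u-\kappa r(z_t-u_r)+\iota r(z_r-u_t)=-f(u)-\kappa(d-\beta)-\iota\alpha,
\end{equation}
and $\kappa\beta-\iota\alpha-f(u)=S$.
\end{proof}

The main choice of $\gamma$ will be the concave function
\begin{equation}
\gamma_0(x)=\begin{cases}x,&x\leq0,\\ \sin x,&0\leq x\leq\pi,\\ \pi-x,&x\geq\pi.\end{cases}
\end{equation}

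\begin{lem}\label{sign}
Let $\gamma=\gamma_0$.
\begin{itemize}
\item[i)] If $p,q\in[0,\pi]$, then $S=z\sin z\sin u$.
\item[ii)] If $q\leq0$ and $q\leq p\leq\pi$, then $S\geq\frac z2(1-\cos p_+)-u_-^3$.
\item[iii)] If $0\leq u\leq2\pi$, then $S\geq0$ for every $z$.
\end{itemize}
\end{lem}

\begin{proof}
Part i) follows from the addition formulas. Let $\phi(x)=x-\sin x$. In case ii), concavity gives $\gamma_0(p)+q\gamma_0'(p)\geq\gamma_0(2u)$, and $2u\leq\pi$. So
\begin{equation}
2S=z(1-\gamma_0'(p))+\gamma_0(p)+q\gamma_0'(p)-\sin2u\geq z(1-\cos p_+)-\phi(2u_-),
\end{equation}
and $\phi(x)\leq x^3/6$ for $x\geq0$.

For iii) it may be assumed that $q\leq p$. Three cases are not covered by i) and ii). If $\pi\leq q$, then $2S=\phi(2u-2\pi)\geq0$. If $q\leq0$ and $p\geq\pi$, then $2S=\pi-2q-\sin2u>0$. If $0\leq q\leq\pi\leq p$, put $y=\pi-q\in[0,\pi]$ and $x=2u-2\pi\in[-y,2\pi]$. Then
\begin{equation}
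2S=H(x,y)=\phi(x)+\phi(y)-\frac x2(1-\cos y).
\end{equation}
This is nonnegative for $-y\leq x\leq0$ because $\phi$ is odd and increasing, and for $\pi\leq x\leq2\pi$ because $\phi(x)\geq x$ there. On the square $[0,\pi]^2$,
\begin{align}
H_x&=(1-\cos x)-\tfrac12(1-\cos y)\geq0&&\text{if }x\geq y,\\
H_y&=1-\cos y-\tfrac x2\sin y\geq0&&\text{if }y\geq x,
\end{align}
where the second line uses $\tan(y/2)\geq y/2$. So $H$ increases along the diagonal from $H(0,0)=0$, and increases away from the diagonal.
\end{proof}

Let
\begin{equation}
M_*=\max_{x\in\R}\,(2\gamma_0(x)+x)=\sqrt3+\frac{2\pi}3<\frac{3\pi}2.
\end{equation}

\begin{lem}\label{maximum}
Let $\lambda\in C^1([-1,1])$ satisfy $0<\lambda<1$ and $|\lambda'|<1$, and let
\begin{equation}\label{T}
\T=\{(t,r):\lambda(t)\leq r\leq1-|t|\}.
\end{equation}
Suppose that $0\leq u\leq2\pi$ in $\T$ and that $z$ solves \eqref{z} there with $\gamma=\gamma_0$. If $d\geq0$ and $p,q\leq M_*$ on the curve $r=\lambda(t)$, then $u(0,1)\leq M_*$.
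\end{lem}

\begin{proof}
By \eqref{eq-d} and Lemma \ref{sign} iii), $d\geq0$ in $\T$. Then \eqref{eq-p} gives $r(\partial_r-\partial_t)p\leq(M_*-p)/2$. So $\sqrt r(p-M_*)$ is a nonincreasing function of $r$ along the side $t=1-r$ of $\T$, and $p(0,1)\leq M_*$. In the same way \eqref{eq-q}, on the side $t=r-1$, gives $q(0,1)\leq M_*$. Finally $u=(p+q)/2$.
\end{proof}

\section{Two Bubbles of the Same Sign}\label{pair}

Lemma \ref{maximum} cannot be started on the axis, because $S$ may be negative where $u<0$. In this section it is started on a bubble instead. The negative part of $S$ inside the bubble is cubic in the distance of $u$ to the bubble. It will be absorbed by the quadratic term of Lemma \ref{sign} i).

\begin{pp}\label{p-pair}
Let $u=u_n$ be smooth solutions on $[-2,2]$ with $u(t,0)\in\{0,\pi\}$, and let $\lambda=\lambda_n\in C^1([-2,2])$ be positive. Assume that as $n\to\infty$, uniformly for $|t|\leq2$:
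\begin{itemize}
\item[a)] $\lambda\to0$ and $\lambda'\to0$;
\item[b)] $u(t,\lambda(t)r)\to Q(r)$, locally uniformly in $r\in(0,\infty)$;
\item[c)] $-o(1)\leq u\leq4$ for $r\leq\lambda(t)$;
\item[d)] $\sup_{r\leq\lambda(t)}\int_{r/2}^r|u_t(t,\rho)|\,d\rho\to0$;
\item[e)] $0\leq u\leq2\pi$ in the region $\T$ of \eqref{T}.
\end{itemize}
Then $u(0,1)\leq M_*$ for all large $n$.
\end{pp}

No bound on the energies is assumed. The proof takes four steps, in which $n$ is large. A small absolute constant $b>0$ will be fixed in Step 3, and $\delta=b/8$. Implicit constants may depend on $b$, but not on $n$.

\subsection{Step 1}

The function $z$ is first constructed for $r\leq\lambda(t)$. Fix a function $\gamma_1$ which equals $\gamma_0$ on $(-\infty,b]$, is smooth on $(0,\infty)$, and satisfies $1/2\leq\gamma_1'\leq1$ everywhere and $\gamma_1'>\cos$ on $(b,\pi]$. Then
\begin{equation}\label{g1}
\gamma_1\gamma_1'>f\quad\text{on }(b,\infty).
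\end{equation}
Indeed, on $(b,\pi/2]$ both factors exceed those of $f$, on $[\pi/2,\pi]$ the right side is nonpositive, and beyond $\pi$ the left side is at least $\pi/4$.

With $\gamma=\gamma_1$, equation \eqref{z} is solved in the form
\begin{equation}
z=r^{-2}\int_0^r\left[\rho^2u_t+\rho(2z-\alpha)\right]d\rho.
\end{equation}
Since $\alpha(u,0)=0$ and $3/2\leq\alpha_z\leq2$, the right side is a contraction of $C([0,1])$ with constant $1/4$. The fixed point is a $C^1$ function of $t$ with values in that space, so $d$ is bounded near the axis. By d), $z=o(1)$ for $r\leq\lambda$. By b), $p,q<b$ for $\delta\lambda/2\leq r\leq2\delta\lambda$, so there the equations for $\gamma_0$ and $\gamma_1$ are the same.

From now on $\gamma=\gamma_1$ for $r\leq\delta\lambda(t)$, and $z$ is continued with $\gamma=\gamma_0$ for $r\geq\delta\lambda(t)$. Lemma \ref{system} holds across the transition. Since $z\alpha\geq0$, it is still true that $z=o(1)$ for $r\leq\lambda$. In this region $S$ is bounded and $0\leq1-\kappa\leq2$.

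\begin{lem}\label{inner}
For $\delta\lambda\leq r\leq\lambda$ it holds that $S\gtrsim z^2$. For $r\leq\delta\lambda$:
\begin{itemize}
\item[i)] $S\geq-u_-^3$, and $S\gtrsim1$ where $u\geq2b$;
\item[ii)] $1-\kappa\leq1/2$ and $1-\kappa\lesssim u^2+S_+^{2/3}$.
\end{itemize}
\end{lem}

\begin{proof}
The first claim follows from b) and Lemma \ref{sign} i). Where $p,q\leq b$, claim i) follows from Lemma \ref{sign}. Elsewhere $b/2\leq u\leq4$, and $S=S(u,0)+z^2R(u,z)$ with $R$ continuous and $R(u,0)=\sin u$ on $[b/2,b]$. So for some $b'\in(b,2b)$ and all small $z$, both terms are nonnegative when $b/2\leq u\leq b'$. On $[b',4]$ the first term has a positive lower bound by \eqref{g1}, and $z=o(1)$. This proves i).

For ii) assume $z\geq0$. Then $1-\kappa\leq\min(1,p_+^2)/2$. If $z\leq|u|$, this is $O(u^2)$. If $z>|u|$, then $q<0<p<2z=o(1)$, and Lemma \ref{sign} ii) gives $p^3\lesssim S_++|u|^3$.
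\end{proof}

Define
\begin{gather}
W(t,r)=\exp\int_r^{\lambda(t)}(1-\kappa)\frac{d\rho}\rho,\\
P(t)=\frac1\lambda\int_0^\lambda S_+W\,dr,\qquad N(t)=\frac1\lambda\int_0^\lambda S_-W\,dr.
\end{gather}
Then $1\leq W\lesssim(\lambda/r)^{1/2}$. Equation \eqref{eq-d} says that $\partial_r(rWd)=SW$. Therefore
\begin{equation}\label{dPN}
d(t,\lambda(t))=P-N,\qquad|d(t,r)|\leq\frac\lambda r(P+N)\quad\text{for }r\leq\lambda.
\end{equation}
By b), $S\to0$ uniformly on $\lambda/L\leq r\leq\lambda$ for every fixed $L$. So $P+N\to0$ uniformly. Choose positive numbers $\epsilon=\epsilon_n\to0$ such that $P+N\leq\epsilon$, and $u_-\leq\epsilon$ for $r\leq\lambda$.

The next two steps prove that for $|t_0|\leq1$
\begin{equation}\label{local}
\int_{|t-t_0|\leq\lambda(t_0)}N\,dt\lesssim\epsilon\int_{|t-t_0|\leq3\lambda(t_0)}(P+N)\,dt.
\end{equation}
In these steps the variables are translated and rescaled so that $t_0=0$ and $\lambda(0)=1$. Then $\lambda=1+o(1)$ on $[-3,3]$. Put
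\begin{equation}
X=\int_{-3}^3(P+N)\,dt.
\end{equation}

\subsection{Step 2}

Here $X$ is shown to control the distance of $u$ to a bubble. On the rectangle $B=[-3,3]\times[1/3,2/3]$, Lemma \ref{inner} and \eqref{dPN} give
\begin{equation}
\|z\|_{L^2(B)}^2+\|d\|_{L^2(B)}^2\lesssim X.
\end{equation}
By b) and the intermediate value theorem there is a $\mu=1+o(1)$ such that, with $\psi=u-Q_\mu$ and $J=\sin Q_\mu$, the function $\psi/J$ has mean zero on $B$. Note that $\psi=o(1)$ for $\delta\lambda\leq r\leq\lambda$. On $B$ one has $\beta=\sin u\cos z$, and $rJ'=J\cos Q_\mu$. So \eqref{z} and \eqref{d} become
\begin{align}
\partial_t(\psi/J)&=\partial_r(z/J)+O(|z|),\\
\partial_r(\psi/J)&=\partial_t(z/J)+O(\psi^2+z^2+|d|).
\end{align}
The inequality of Ne\v cas \cite{Ne} states that $\|g\|_{L^2(B)}\lesssim\|\nabla g\|_{H^{-1}(B)}$ for $g\in L^2(B)$ of mean zero. After the term $\psi^2$ is absorbed, it yields
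\begin{equation}\label{psiB}
\|\psi\|_{L^2(B)}\lesssim X^{1/2}.
\end{equation}

Let $0\leq\chi(r)\leq1$ be smooth, equal to $1$ for $r\leq1/3$ and to $0$ for $r\geq2/3$. Put $w=\chi\psi$ and $h(r)=\|w(\cdot,r)\|_{L^2(|t|\leq2+r)}$. Since $|\Box\psi|\leq r^{-2}|\psi|$, Lemma \ref{riemann} and \eqref{psiB} give
\begin{equation}
h(r)\leq k(r)+CX^{1/2}r^{-1/2},\qquad k(r)=\int_r^1\log\frac\rho r\;h(\rho)\frac{d\rho}\rho.
\end{equation}
In the variable $s=-\log r$ this reads $k''\leq k+CX^{1/2}e^{s/2}$, with $k=k'=0$ at $s=0$. Hence $k\lesssim X^{1/2}e^s$, and
\begin{equation}\label{crude}
\|w(\cdot,r)\|_{L^2(|t|\leq2)}\lesssim X^{1/2}/r.
\end{equation}

\subsection{Step 3}

The bound \eqref{crude} is now improved by using the boundedness of $u$ at the axis. For $1\leq a\leq2$ let $\Phi(a)$ be the $L^{2,\infty}$ norm of $w$ on $|t|\leq a$. It is finite. For $a<a'\leq2$ let $0\leq\zeta(t)\leq1$ be a cutoff equal to $1$ on $[-a,a]$ and supported in $[-a',a']$, with $|\zeta^{(j)}|\lesssim(a'-a)^{-j}$. Then $y=\zeta w$ solves \eqref{linear} with $F_1=-2\zeta'w$, $F_2=2\zeta\chi'\psi$, and
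\begin{equation}
F=\zeta\chi\left[f(u)-f(Q_\mu)-\psi\right]+r^2(\zeta''w-\zeta\psi\Delta\chi).
\end{equation}
By \eqref{psiB} and \eqref{crude}, the functions $F_1$, $F_2$ and the second term of $F$ contribute $O((a'-a)^{-2}X^{1/2})$ to the right side of \eqref{weak}.

Since $1-f'(x)=2\sin^2x$, the first term of $F$ is bounded by an absolute constant times $\zeta|w|\min(1,r^2+\psi^2)$. The term $r^2|w|$, and the whole region $r\geq1/3$, are handled by \eqref{crude}. In the region $r\leq1/3$, where $w=\psi$, the set $\{|\psi|>2b\}$ lies in $\{r\leq\delta\lambda,\ u\geq2b\}$. By Lemma \ref{inner} i) it has measure $O(X)$, and $w$ is bounded on it. Finally,
\begin{equation}
\iint_{|t|\leq a',\ |w|\leq2b}|w|^6\leq\Phi(a')^2\int_0^{2b}6s^3\,ds=24\,b^4\Phi(a')^2.
\end{equation}
Lemma \ref{l-weak} therefore gives
\begin{equation}
\Phi(a)\leq C_0b^2\Phi(a')+C(a'-a)^{-2}X^{1/2},
\end{equation}
where $C_0$ does not depend on $b$. Fix $b$ so that $C_0b^2\leq1/8$. Iteration along $a_i=2-2^{-i}$ shows that $\Phi(1)^2\lesssim X$. Since $\psi$ is bounded and $u_-\leq\min(\epsilon,|\psi|)$, it follows that
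\begin{equation}\label{cubic}
\int_{-1}^1\int_0^{\delta\lambda}|\psi|^3\,dr\,dt\lesssim X,\qquad\int_{-1}^1\int_0^{\delta\lambda}u_-^3\,dr\,dt\lesssim\epsilon X.
\end{equation}

It remains to account for the weight $W$. Let
\begin{equation}
m(t)=\int_0^{\delta\lambda}(|\psi|^3+S_+)\,dr,
\end{equation}
so that $\int_{-1}^1m\,dt\lesssim X$. By Lemma \ref{inner} ii) and H\"older's inequality, $\log W\lesssim1+(m/r)^{2/3}$. So $W\lesssim1$ for $r\geq m$. For $r\leq m$ the bound $1-\kappa\leq1/2$ then gives $W\lesssim(m/r)^{1/2}$. By Lemma \ref{inner} i),
\begin{equation}
N(t)\lesssim\int_0^{\delta\lambda}u_-^3\,dr+\epsilon^3m(t).
\end{equation}
Together with \eqref{cubic}, this proves \eqref{local}.

\subsection{Step 4}

Return to the original variables. Estimate \eqref{local} says that $d$ is nonnegative on average along the curve $r=\lambda(t)$. A small change of $z$ will make it nonnegative pointwise.

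Parametrize the curve by $s=\int_0^tdt/\lambda$, and let $\Sigma$ be the image of $[-1,1]$. Outside $\Sigma$ redefine $P=\epsilon$ and $N=0$. This does not increase $N$ and does not decrease $P+N$. So \eqref{local} implies
\begin{equation}
\int_{|s-s_0|\leq1/2}N\,ds\lesssim\epsilon\int_{|s-s_0|\leq5}(P+N)\,ds\qquad\text{for all }s_0\in\R.
\end{equation}
Let $\av g=\frac12e^{-|s|}*g$, so that $\partial_s^2\av g=\av g-g$. This kernel changes by a bounded factor under bounded translations. Hence $\av N\lesssim\epsilon\av{P+N}$, and for large $n$
\begin{equation}\label{average}
\av{P-N}\geq\tfrac12\av{P+N}.
\end{equation}
The function $\eta=\partial_s\av{P-N}$ satisfies
\begin{equation}
|\eta|\leq\av{P+N}\leq\epsilon,\qquad\partial_s\eta=\av{P-N}-(P-N).
\end{equation}

For $|t|<1$ let $\tilde z$ be the solution of \eqref{z}, with $\gamma=\gamma_0$, that equals $z+\eta$ on the curve. It exists for all $r\geq\lambda(t)$, because $\alpha$ is Lipschitz. Denote the associated quantities by tildes. Differentiating along the curve and using \eqref{z},
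\begin{equation}
\lambda(\tilde z_t-z_t)=\partial_s\eta+\lambda'(\tilde\alpha-\alpha).
\end{equation}
On the curve $|\tilde\alpha-\alpha|\leq2|\eta|$ and $\tilde\beta-\beta=\sin u\,(\cos(z+\eta)-\cos z)=o(1)\eta$. So, by \eqref{dPN} and \eqref{average},
\begin{equation}
\tilde d=d+\partial_s\eta+o(1)\eta=\av{P-N}+o(1)\av{P+N}\geq0
\end{equation}
there. Also $\tilde p,\tilde q=\pi/2+o(1)<M_*$ on the curve. By e), Lemma \ref{maximum} applies to $\tilde z$. This proves Proposition \ref{p-pair}.

\section{The Bound Near the Axis}\label{axis}

\begin{pp}\label{p-axis}
There is an $\epsilon_0>0$ such that every smooth solution which is $\epsilon_0$-quiet on $\Omega(t_0,a)$ satisfies $|u(t_0,r)|<3\pi/2$ for $r\leq\epsilon_0a$.
\end{pp}

Suppose that this fails for a sequence $\epsilon_n\to0$ and solutions $u_n$, with $t_0=0$ and $a=1$. Let $L_n=\epsilon_n^{-1/2}$. Start from a point $(0,r)$ with $r\leq\epsilon_n$ and $|u_n|\geq3\pi/2$. Whenever possible, move from the current point $(t,r)$ to a point $(t',r')$ with
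\begin{equation}
|t'-t|\leq L_nr,\qquad r'\leq r/2,\qquad|u_n(t',r')|\geq3\pi/2.
\end{equation}
The total displacement in time is at most $2\epsilon_n^{1/2}$. The process stops, because $u_n$ is continuous and vanishes on the axis. Translate and rescale so that the last point is $(0,1)$. Then $u_n$ is $\epsilon_n$-quiet on $\Omega(0,L_n)$, and
\begin{equation}\label{selected}
|u_n(0,1)|\geq\frac{3\pi}2,\qquad|u_n|<\frac{3\pi}2\quad\text{for }|t|\leq L_n,\ r\leq\frac12.
\end{equation}

\begin{lem}\label{limits}
Let $(t_n,r_n)$ be any bounded sequence with $r_n>0$, and let $U_n(t,r)=u_n(t_n+r_nt,r_nr)$. Along a subsequence, $U_n$ converges locally uniformly on $\R\times(0,\infty)$ to a constant $m\pi$ or to a bubble, and $\partial_tU_n(0,\cdot)\to0$ in $L^2_{loc}(0,\infty)$.
\end{lem}

\begin{proof}
The $U_n$ are $\epsilon_n$-quiet on rectangles $\Omega(0,L_n')$ with $L_n'\to\infty$. On these rectangles $|U_n|\leq3\pi/2$ for $r\leq c$, with some $c>0$. In particular $\partial_tU_n\to0$ in $L_r^\infty L_t^2$ on compact subsets of $\R\times(0,\infty)$. Let $\zeta(t)\geq0$ be a test function of integral one, and let $V_n(r)=\int\zeta U_n\,dt$. Then, locally uniformly,
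\begin{equation}
U_n-V_n\to0,\qquad\Delta V_n-r^{-2}f(V_n)\to0.
\end{equation}
As $f$ is bounded and $V_n$ is bounded on $(0,c]$, the $V_n$ are bounded in $C^2_{loc}(0,\infty)$. So a subsequence of $U_n$ converges locally uniformly to a static solution $U$. It is bounded near zero, so $c_U\leq0$.

Both $U_n-U$ and $\Box(U_n-U)$ tend to zero locally uniformly. Multiplying the second by the first and by the square of a cutoff, and using $\partial_tU_n\to0$, shows that $U_n\to U$ in $H^1_{loc}$. The local energy inequality for $U_n-U$ then gives $\partial_tU_n(0,\cdot)\to0$ in $L^2_{loc}$.

It remains to show that $c_U\geq0$. On bounded subsets of $\{0<r\leq c\}$, quietness gives $r\partial_tU_n\to0$ in $L^2$, up to the axis. Multiply $r^2\Box U_n=f(U_n)$ by $U_n$ and by the square of a cutoff supported in $r<c$, which need not vanish on the axis. Integration by parts shows that $r\partial_rU_n$ is bounded in $L^2$ on bounded subsets of $\{0<r\leq c/2\}$. Now use the virial identity
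\begin{equation}
\partial_t(2r^2u_tu_r)=\partial_r\left(r^2u_t^2+r^2u_r^2-\sin^2u\right)-2ru_t^2.
\end{equation}
Let $\chi(r)$ be smooth and nonincreasing, equal to $1$ near zero and to $0$ for $r\geq c/2$. Testing with $\zeta\chi$ gives, for $u=U_n$,
\begin{equation}
\iint\zeta|\chi'|\left(r^2u_t^2+r^2u_r^2-\sin^2u\right)\geq-2\iint\zeta'\chi\,r^2u_tu_r.
\end{equation}
The left side tends to $c_U$ and the right side to zero. So $c_U=0$, and subsection \ref{harmonic} identifies $U$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-axis}]
Since the points in Lemma \ref{limits} are arbitrary, its consequences hold uniformly on $\Omega(0,20)$. To locate the bubbles, fix an even test function $\vartheta\geq0$ of integral one and put
\begin{equation}
\bar u(t,r)=\iint u(t+r\tau,re^\sigma)\,\vartheta(\tau)\vartheta(\sigma)\,d\tau\,d\sigma.
\end{equation}
This operation commutes with time translations and scaling, and turns locally uniform convergence into $C^1_{loc}$ convergence. Also $0<\bar Q<\pi$, $\bar Q'>0$, and $\bar Q(1)=\pi/2$, the last because $Q(r)+Q(1/r)=\pi$.

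Let $Z_n=\{\cos\bar u_n=0\}\cap\Omega(0,20)$. If $(t_n,r_n)\in Z_n$, the limit in Lemma \ref{limits} must be $m\pi\pm Q$. So for large $n$ the set $Z_n$ is locally a graph over $t$ with slope $o(1)$, across which $\bar u_n$ is strictly monotone. For each $n$ it is closed and stays away from the axis. The components of $Z_n$ that meet $\{r\leq10\}$ are therefore finitely many graphs
\begin{equation}
0<\lambda_1(t)<\lambda_2(t)<\cdots,\qquad|t|\leq20.
\end{equation}
Their number may depend on $n$. Uniformly in $j$ and $t$, $\lambda_j'\to0$ and $\lambda_j/\lambda_{j+1}\to0$, the latter because $\bar Q$ takes the value $\pi/2$ only once. Put $\lambda_0=0$. In the region immediately outside $\lambda_j$ there is an integer $m_j$ with $|\bar u_n-m_j\pi|<\pi/2$. These integers satisfy $m_0=0$ and $m_j-m_{j-1}=\pm1$.

By \eqref{selected}, the limit at the points $(0,1)$ is $\pm(\pi+Q_\mu)$ with $1/2\leq\mu\leq1$. So $|m_i|=2$ for some $i$ with $\lambda_i(0)\leq2$. Hence there is a least $j\geq1$ with
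\begin{equation}
m_{j+1}-m_j=m_j-m_{j-1},
\end{equation}
and $j+1\leq i$. By minimality $m_0,\dots,m_j$ alternate between two values. After a symmetry $u\to m\pi\pm u$,
\begin{equation}
m_0,\dots,m_j\in\{0,1\},\qquad(m_{j-1},m_j,m_{j+1})=(0,1,2).
\end{equation}
Rescale so that $\lambda_{j+1}(0)=1$, and put $\lambda=\lambda_j$. Then $u_n(0,1)\to3\pi/2$.

The hypotheses of Proposition \ref{p-pair} are now checked. Conditions a) and b) follow from the properties of the graphs, and d) from the last statement of Lemma \ref{limits}. For c), take points with $r_n\leq\lambda(t_n)$ and a corresponding limit $U$. If $U$ is constant, it is $0$ or $\pi$. If $U$ is a bubble, then exactly one of the $\lambda_l(t_n)$ is comparable to $r_n$, and $U$ joins $m_{l-1}\pi$ to $m_l\pi$. Here $l\leq j$, since otherwise $\lambda_j(t_n)$ would also be comparable to $r_n$. In both cases $0\leq U\leq\pi$, which proves c). Finally, $\T$ lies between $\lambda_j$ and $\lambda_{j+1}$. Limits taken at points of $\T$ thus have $\bar U(1)$, and so also $U(1)$, in $[\pi/2,3\pi/2]$. This proves e).

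Proposition \ref{p-pair} gives $u_n(0,1)\leq M_*<3\pi/2$, a contradiction.
\end{proof}

\section{The Conclusion of the Argument}\label{end}

\begin{proof}[Proof of Theorem \ref{thm-axis}]
Let $u$ be a solution on $[-3,3]$. If it is smooth, Propositions \ref{p-quiet} and \ref{p-axis} show that the times $t\in[-1,1]$ with $\sup_{r\leq a}|u|>3\pi/2$ form a set of measure $O(Ea^{1/4})$. (For $a>\epsilon_0$ this is trivial.) By approximation and Fatou's lemma the same holds for all solutions of finite energy. Now cover the interior of $I$ by Whitney intervals $I_l$ whose closed triples lie in $I$, with $\sum|I_l|^{3/4}\lesssim|I|^{3/4}$. By scaling, $I_l$ contributes $O(Ea^{1/4}|I_l|^{3/4})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-bound}]
By continuity in $r_0$, scaling, and approximation, it is enough to bound $u(0,1)$ for a smooth solution on $[-1,1]$. Let $a=E^{-12}$. Let $\chi$ be a cutoff at scale $a$, equal to $0$ for $r\leq a/2$ and to $1$ for $r\geq a$. Lemma \ref{riemann}, the bound $|f|\leq1/2$, and \eqref{trivial} give
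\begin{equation}
|u(0,1)|\lesssim\int_{a/2}^1\log\frac1\rho\,\frac{d\rho}\rho+\sup_{a/2\leq\rho\leq a}\int K(s;1,\rho)|u(s,\rho)|\,ds+E\sqrt a.
\end{equation}
The first term is $O(\log^2E)$ and the last is $O(1)$. In the middle term, the times with $|u(s,\rho)|\leq3\pi/2$ contribute $O(\log E)$. By Theorem \ref{thm-axis} the other times form a set of measure $O(E^{-2})$. By \eqref{F},
\begin{equation}
K(s;1,\rho)\lesssim\frac{\log E}{\sqrt{(1-\rho)^2-s^2}},
\end{equation}
so the integral of $K$ over that set is $O(E^{-1}\log E)$. By \eqref{trivial} these times also contribute $O(\log E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-large}]
If the first statement fails, there are $A_n\to\infty$ and solutions $u_n$ on $[0,T]$ such that the data of $v_n=u_n/A_n$ converge to $\varphi$ in $\Hs$. Since $\En(u_n)\lesssim A_n^2$, the $v_n$ are bounded in $H^1_{loc}([0,T]\times\R^2)$. Also $|\Box v_n|\leq A_n^{-1}r^{-2}$. Any weak limit therefore satisfies the weak form of the free Cauchy problem with data $\varphi$, for test functions vanishing near the axis. A point has zero $H^1$ capacity in $\R^2$, so this restriction can be dropped, and the limit is $v$. On the other hand, Theorem \ref{thm-bound} gives
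\begin{equation}
|v_n(t,r)|\lesssim A_n^{-1}\log^2A_n\qquad\text{for }0<r<t<T-r.
\end{equation}
So $v$ vanishes there, contrary to $T>T_*(\varphi)$.

Next, $v$ becomes smooth after mollification in $t$, so its trace on the axis is a distribution. By Poisson's formula, for $t>0$,
\begin{equation}
v(t,0)=\partial_t\mathcal A\varphi_0+\mathcal A\varphi_1,\qquad\mathcal Ag(t)=\int_0^t\frac{g(r)\,r\,dr}{\sqrt{t^2-r^2}}.
\end{equation}
This vanishes on $(0,T_*)$. Abel's identity
\begin{equation}
\int_0^R\frac{\mathcal Ag(t)\,t\,dt}{\sqrt{R^2-t^2}}=\frac\pi2\int_0^Rg(r)\,r\,dr
\end{equation}
shows that $g=0$ on $(0,R)$ whenever $\mathcal Ag=0$ there. Also $\mathcal A\varphi_0(t)\to0$ as $t\downarrow0$. This proves iii), by adding and subtracting the two traces. With finite speed of propagation it also proves the formula for $T_*$ in ii). The solution with data $A\varphi$ vanishes near the axis until the time $\inf\operatorname{supp}\varphi$ and cannot blow up earlier, which gives the rest of ii). In case i), for large $t$,
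\begin{equation}
\mathcal A\varphi_i(t)=\sum_{k\geq0}c_kt^{-2k-1}\int_0^\infty\varphi_i\,r^{2k+1}\,dr,\qquad c_k>0.
\end{equation}
The series for $\partial_t\mathcal A\varphi_0$ has only even powers of $t$ and that for $\mathcal A\varphi_1$ only odd ones. If $T_*=\infty$, then all these moments vanish, and $\varphi=0$ by the Weierstrass theorem.

Finally, suppose that a smooth solution has $|u_r(t,0)|\leq M$ on $[0,T_+)$, with $T_+<\infty$ and $M>0$. Use Lemma \ref{system} with $\gamma(x)=x$ and $z=r^{-2}\int_0^r\rho^2u_t\,d\rho$. Then $z=O(r^2)$ near the axis and $rd=\int_0^r(u-f(u))\,d\rho$. For $T'<T_+$ let $m(r)$ be the maximum of $|p|$ and $|q|$ over $r\leq t\leq T'-r$. Equations \eqref{eq-p} and \eqref{eq-q} give
\begin{equation}
\left(\frac mr\right)'\leq r^{-3}\int_0^rm^3\,d\rho\quad\text{a.e.},\qquad\limsup_{r\downarrow0}\frac mr\leq M.
\end{equation}
Hence $m\leq2Mr$ for $r<1/M$, for every $T'$. So $u$ tends to zero uniformly in the backward light cone of $(T_+,0)$. This contradicts the theorem of \cite{St}, by which rescalings of $u$ inside that cone converge to a nonconstant harmonic map.
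\end{proof}

\begin{proof}[Proof of Corollary \ref{degree}]
Let $u(0,\infty)=m\pi$ with $|m|\geq2$, and suppose that $T_+=\infty$. By \cite{DKMM} or \cite[Theorem 1]{JL},
\begin{equation}
u(t)=m\pi+\sum_j\pm(Q_{\lambda_j(t)}-\pi)+u_L(t)+o(1)\quad\text{in }\Hs\text{ as }t\to\infty,
\end{equation}
where the sum is finite, $\lambda_j(t)=o(t)$, and $u_L$ is a finite energy solution of $\Box u_L=r^{-2}u_L$. Such a $u_L$ tends to zero uniformly, by dispersion and density. So $u(t,ct)\to m\pi$ for every $c>0$. Theorem \ref{thm-axis} with $I=[T,2T]$, $a=2cT$, and $T$ large now gives $1\leq CE(2c)^{1/4}$, which is false for small $c$. The same argument applies to $T_-$.
\end{proof}

\appendix

\section{An Analysis of the Linear Operators}\label{appendix}

The first lemma concerns $\Box$, with $r$ as the evolution variable. Let
\begin{equation}
\F(\sigma)=P_{-1/2}(1+2\sigma)=\frac2\pi\int_0^{\pi/2}\frac{d\theta}{\sqrt{1+\sigma\sin^2\theta}},\qquad\sigma\geq0,
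\end{equation}
where $P_{-1/2}$ is the Legendre function. The integral shows that $\F$ is positive, decreasing, and convex, that $\F(0)=1$, and that
\begin{equation}\label{F}
\sigma|\F'|\leq\tfrac12\F,\qquad\F(\sigma)\lesssim(1+\sigma)^{-1/2}\log(2+\sigma).
\end{equation}
Define
\begin{equation}\label{K}
K(\tau;r,\rho)=\frac{\F(\sigma)}{2\sqrt{r\rho}}\,1_{|\tau|<|r-\rho|},\qquad\sigma=\frac{(r-\rho)^2-\tau^2}{4r\rho}.
\end{equation}

\begin{lem}\label{riemann}
\begin{itemize}
\item[i)] Let $w(t,r)$ and $\chi(r)$ be smooth, with $\chi'$ compactly supported in $(0,\infty)$. Then, with $K=K(t-s;r,\rho)$,
\begin{align}
\chi(r)w(t,r)&=\iint K\left[\chi\Box w+2\chi'w_\rho+w\Delta\chi\right]\rho\,ds\,d\rho\\
&=\iint K\left[\chi\Box w-w\Delta\chi\right]\rho\,ds\,d\rho-2\iint\rho\,\partial_\rho K\,\chi'w\,ds\,d\rho.\nonumber
\end{align}
The integrals are over $\rho>r$ if $\chi$ vanishes near infinity, and over $\rho<r$ if $\chi$ vanishes near zero.
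\item[ii)] $0\leq K\leq(4r\rho)^{-1/2}$ and $\int K\,d\tau=|\log(\rho/r)|$. On its support $K$ increases with $|\tau|$, and the measure $\partial_\tau K$ has mass at most $2(r\rho)^{-1/2}$.
\item[iii)] As measures in $\tau$, $|\rho\,\partial_\rho K|\leq K+\mathfrak m$, where $\mathfrak m$ has mass at most $3\sqrt{\rho/r}$.
\end{itemize}
\end{lem}

\begin{proof}
The conjugate $\sqrt r\,\Box\,r^{-1/2}=\partial_r^2-\partial_t^2+(2r)^{-2}$ is an Euler--Poisson--Darboux operator, whose Riemann function is $P_{-1/2}((r^2+\rho^2-\tau^2)/(2r\rho))$, see \cite{Co}. The first line of i) is Riemann's formula for $\chi w$. The second follows by integration by parts. The value of $\int K\,d\tau$ is found by taking $w$ independent of $t$, and the rest of ii) follows from the monotonicity of $\F$.

For iii), note that $\rho\,\partial_\rho\sigma=-\sigma+(\rho-r)/(2r)$. By \eqref{F}, the derivative of $\rho^{-1/2}$ and the term $-\sigma\F'$ together contribute at most $K$. The two endpoints contribute point masses of total size $\sqrt{\rho/r}$. For the remaining term use $\sigma\geq(|r-\rho|-|\tau|)|r-\rho|/(4r\rho)$. Since $|\F'|$ is decreasing and has integral one, $\int|\F'(\sigma)|\,d\tau\leq8r\rho/|r-\rho|$. So this term has mass at most $2\sqrt{\rho/r}$.
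\end{proof}

The second lemma concerns the linearization of \eqref{wm} at zero. Its solutions decay like $r^{-1/2}$ along light rays, so the estimate is of weak type.

\begin{lem}\label{l-weak}
Let $y,F,F_1,F_2$ be real, smooth, and compactly supported in $\R\times[0,\infty)$, and suppose that
\begin{equation}\label{linear}
\Box y-\frac y{r^2}=\frac F{r^2}+\partial_tF_1+\frac1r\partial_r(rF_2).
\end{equation}
Then
\begin{equation}\label{weak}
\|y\|_{L^{2,\infty}}\lesssim\|F\|_{L^2}+\sum_{i=1,2}\int_0^\infty\|F_i(\cdot,r)\|_{L^2_t}\sqrt r\,dr.
\end{equation}
\end{lem}

\begin{proof}
Take the Fourier transform in $t$. It is enough to treat frequencies $\omega>0$. Let $J_1$, $Y_1$ be the Bessel functions, and let $G(x,\xi)=\frac\pi2J_1(\min(x,\xi))Y_1(\max(x,\xi))$. Green's identity has no boundary term at $\rho=0$, since $y$ is smooth there and $J_1(0)=0$. It gives
\begin{equation}\label{green}
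\hat y(\omega,r)=\int_0^\infty\left[G\frac{\hat F}\rho+i\omega\rho\,G\hat F_1-\omega\rho\,\partial_\xi G\,\hat F_2\right]d\rho,
\end{equation}
where $G$ and $\partial_\xi G$ are evaluated at $(\omega r,\omega\rho)$.

Let $\vartheta$ be an even test function equal to $1$ near zero. For $Z=J_1$ or $Z=(1-\vartheta)Y_1$,
\begin{equation}\label{star}
\text{the multiplier }\omega^{1/2}Z(\omega r)\text{ maps }L^2_t\text{ to }L^{2,\infty}_{t,r}.
\end{equation}
Indeed, $Z(x)=x^{-1/2}(1-\vartheta(x))\sum_\pm c_\pm e^{\pm ix}+e(x)$ with $e\in L^2(0,\infty)$. By Plancherel's theorem the part coming from $e$ maps into $L^2_{t,r}$. The other part, applied to a function $g$ with positive frequencies, is bounded by $Cr^{-1/2}\sum_\pm\mathcal Mg(t\pm r)$, where $\mathcal M$ is the Hardy--Littlewood maximal function. The set where $r^{-1/2}\mathcal Mg(t\pm r)>s$ has measure $s^{-2}\|\mathcal Mg\|_{L^2}^2$. This proves \eqref{star}.

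\textbf{The term $F$.} Write $G=\frac\pi2(1-\vartheta(x))Y_1(x)J_1(\xi)+\tilde G$. The first part is covered by \eqref{star}, because
\begin{equation}
\left|\int_0^\infty J_1(\omega\rho)\hat F\,\frac{d\rho}\rho\right|\lesssim\omega^{1/2}\|\hat F(\omega,\cdot)\|_{L^2}.
\end{equation}
The second satisfies $|\tilde G|\lesssim\min(1,\xi/x)$. Its kernel in \eqref{green} is thus $O(1/\max(r,\rho))$, which is bounded on $L^2(0,\infty)$ by Hardy's inequality.

\textbf{The terms $F_1$, $F_2$.} The space $L^{2,\infty}$ is normable. By Minkowski's inequality and scaling, it is enough to show that the multipliers $\omega G(\omega r,\omega)$ and $\omega\,\partial_\xi G(\omega r,\omega)$ map $L^2_t$ to $L^{2,\infty}_{t,r}$. For $r<1$ they have the form $J_1(\omega r)a(\omega)$ with $|a|\lesssim\omega^{-1}+\omega^{1/2}$. The frequencies $\omega\geq1$ are covered by \eqref{star}, and for $\omega\leq1$ the multiplier is $O(r)$, which is in $L^2(0,1)$. For $r>1$ they have the form $Y_1(\omega r)a(\omega)$ with $|a|\lesssim\min(\omega,\omega^{1/2})$. The part with the factor $1-\vartheta(\omega r)$ is covered by \eqref{star}, and the part with $\vartheta(\omega r)$ is $O(1/r)$, which is in $L^2(1,\infty)$.
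\end{proof}

\end{document}
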